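\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defin}{Definition}

\title{Shadowing time of typical pseudotrajectories:\\
the Hammel--Yorke--Grebogi law for the quadratic family\\
and polynomial bounds for nonuniformly hyperbolic attractors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Abstract}

We prove the Hammel--Yorke--Grebogi conjecture for the quadratic (logistic) family. For almost every nonhyperbolic parameter, a pseudotrajectory with random errors of size $d$ is shadowed with precision $C\sqrt d$ during a time of order $1/\sqrt d$. Both orders are optimal, and the normalized time converges to an exponential law with an explicit rate. In any dimension, we bound the shadowing time from below in terms of the distribution of the hyperbolicity constant of an SRB measure. For the H\'enon attractors of Benedicks and Carleson this gives a polynomial shadowing time.

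\section{Introduction}

Shadowing theory asks whether an approximate trajectory, such as one produced by a computer, stays near an exact one. Near a hyperbolic set it does, by the theorems of Anosov \cite{An} and Bowen \cite{Bo}; see the books \cite{Pi,Pa}.

Strong forms of shadowing turn out to characterize structural stability. Tikhomirov \cite{T1} proved this for $C^1$-robust Lipschitz shadowing of vector fields, and the robustness assumption was later removed \cite{PT,PPT}. Many chaotic systems that are studied numerically are not structurally stable. For them the question is how long, and how precisely, a typical pseudotrajectory is shadowed. On the basis of experiments with the logistic and H\'enon maps, Hammel, Yorke and Grebogi \cite{HYG1,HYG2} conjectured that errors of size $d$ allow shadowing with precision about $\sqrt d$ for about $1/\sqrt d$ steps.

Our aim is to prove this law for the logistic family and to find a sufficient condition for it in higher dimensions.

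\section{Basic notation and results}

Let $f$ be a map of $\RR^m$ to itself.

\begin{defin}
A sequence $(x_n)_{n\ge0}$ is a \emph{$d$-pseudotrajectory} of $f$ if $|x_{n+1}-f(x_n)|\le d$ for all $n$. Its \emph{shadowing time} $T(\eps)$ is the supremum of the integers $N$ for which there is a point $y$ with
$$|f^n(y)-x_n|\le\eps,\qquad 0\le n\le N.$$
\end{defin}

Below, $N\ge1$ and $\eps>0$ are functions of $d$, and limits are taken as $d\to0$.

Consider first the family $f(x)=1-ax^2$, $0<a<2$, which is the logistic family in other coordinates. It acts on $I=[-b_*,b_*]$, where $-b_*$ is the negative fixed point. Put
$$c_n=f^n(0),\qquad D_n=(f^n)'(1),\qquad B_r=(-r,r).$$

\begin{defin}
The parameter $a$ is \emph{stochastic} if
\begin{equation}\label{CE}
\liminf_{n\to\infty}\frac1n\log|D_n|>0,\qquad
\lim_{n\to\infty}\frac1n\log|c_n|=0 .
\end{equation}
\end{defin}

By the theorems of Lyubich \cite{Ly} and Avila and Moreira \cite{AM}, for almost every $a$ either $f$ has an attracting periodic orbit or $a$ is stochastic. In the first case almost every point $x_0$ is attracted to this orbit, and $d$-pseudotrajectories starting at $x_0$ stay forever within $O(d)$ of its trajectory. In the second case $f$ has a unique absolutely continuous invariant probability $\mu$. We show in Lemma \ref{dens} that the limit
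$$\rho=\lim_{r\to0}\frac{\mu(B_r)}{2r}$$
exists and is positive.

We consider pseudotrajectories
\begin{equation}\label{noise}
x_{n+1}=f(x_n)+d\xi_n,\qquad |\xi_n|\le1,
\end{equation}
where $x_0$ is random and has an absolutely continuous law $\nu$ on $I$. Put
$$\Xi_n=\sum_{k\ge0}\frac{\xi_{n+k}}{D_k}.$$
These sums are uniformly bounded by (\ref{CE}).

\begin{thm}\label{Quad}
Let $a$ be stochastic.
\begin{enumerate}
\item[(a)] If $N=o(d^{-1/2})$ and $dN=o(\eps)$, then $\PP(T(\eps)\ge N)\to1$, uniformly over all nonrandom sequences $(\xi_n)$.
\end{enumerate}
Now let the $\xi_n$ be independent of each other and of $x_0$, with a common symmetric law that is not concentrated at $0$.
\begin{enumerate}
\item[(b)] There is $C_0=C_0(a)$ with the following property. If $C_0\sqrt d\le\eps\le d^{\alpha}$ for some fixed $\alpha>0$, then for every $t>0$
$$\PP\bigl(T(\eps)\ge t/\sqrt d\,\bigr)\to e^{-\kappa t},\qquad
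\kappa=2\rho\,\EE\sqrt{\max(\Xi_0,0)/a}>0 .$$
\item[(c)] If $\eps=o(\sqrt d)$, then $\sqrt d\,T(\eps)\to0$ in probability.
\end{enumerate}
\end{thm}

Thus no precision that is a power of $d$ can be kept for much longer than $1/\sqrt d$ steps, and on this time scale the precision $\sqrt d$ cannot be improved.

Now let $f$ be a $C^2$ diffeomorphism of $\RR^m$ and let $\mu$ be a \emph{hyperbolic SRB measure}. By this we mean an ergodic invariant probability with compact support, whose Lyapunov exponents are nonzero and not all negative, and whose conditional measures on unstable manifolds are absolutely continuous. Denote by $\Pi^s(z)$, $\Pi^u(z)$ the projectors of the Oseledets splitting $E^s(z)\oplus E^u(z)$.

\begin{defin}
The measure $\mu$ has \emph{tail exponent} $\beta\in(0,2)$ if for some $\chi,C>0$ the function
$$\ell(z)=\sup_{k\ge0}e^{\chi k}\max\bigl(\|Df^k(z)\Pi^s(z)\|,\ \|Df^{-k}(z)\Pi^u(z)\|\bigr)$$
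satisfies $\mu(\ell>t)\le Ct^{-\beta}$ for all $t>0$.
\end{defin}

\begin{thm}\label{SRB}
Let $\mu$ have tail exponent $\beta$. Let $x_0$ have law $\mu$ and let $x_{n+1}=f_n(x_n)$, where the maps $f_n$ satisfy $\|f_n-f\|_{C^1}\le d$ on a fixed neighborhood of the support of $\mu$. If
$$N=o(d^{-\beta/2}),\qquad dN^{1/\beta}=o(\eps),$$
then $\PP(T(\eps)\ge N)\to1$, uniformly over all sequences $(f_n)$.
\end{thm}

By uniformity, the $f_n$ may also be random and independent of $x_0$. The value $\beta=1$ gives the exponents of Hammel, Yorke and Grebogi.

\begin{cor}
For each H\'enon map $(x,y)\mapsto(1-ax^2+y,\,bx)$ in the positive measure set of parameters studied in \cite{BC,BY1,BY2}, there is $\gamma>0$ such that $\PP(T(\sqrt d)\ge d^{-\gamma})\to1$ for the pseudotrajectories of Theorem \ref{SRB}.
\end{cor}

We now describe the closest earlier results. Chow and Palmer \cite{CP} and Sauer and Yorke \cite{SY} gave criteria that certify the shadowing of a given finite pseudotrajectory. Our deterministic estimates are of the same type; what has to be added is how often such a criterion holds. Tikhomirov \cite{T2} showed that a $C^2$ diffeomorphism is structurally stable if \emph{all} its $d$-pseudotrajectories of length $d^{-\omega}$ are shadowed with precision $O(d^\theta)$, where $\theta>1/2$ and $\theta+\omega>1$. The exponents in Theorem \ref{Quad}(a) reach the borderline $\theta+\omega=1$. In \cite{T3} he estimated the probability of shadowing for linear skew products. Katok and Kifer \cite{KK} compared short pieces of random and exact trajectories of Misiurewicz maps in order to prove stochastic stability.

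Our proofs run shadowing in the opposite direction. We fix the errors, start with an exact trajectory, and construct a pseudotrajectory near it. This defines an injective change of the initial point. Its Jacobian can be computed up to the critical time scale, so only the statistics of the unperturbed map are needed.

\section{Proof of Theorem \ref{Quad}}

We write $y_n=f^n(y_0)$, denote Lebesgue measure by $|A|$, and take preimages in $I$. The constants $C,c>0$ and $\lambda>1$ may change from line to line. Approximating $\nu$ in total variation, we may assume that it has a continuous density $\varrho$ with compact support inside $I$. We may also assume that $\alpha<1/2$. Put $M=\lceil(\log d)^2\rceil$.

We use the following known properties of stochastic parameters.
\begin{enumerate}
\item[(F1)] The intervals of monotonicity of $f^n$ have length at most $C\lambda^{-n}$ \cite{NS}.
\item[(F2)] $|f^{-n}(B_r)|\le Cr$ for all $n$ and $r$ \cite{NvS}.
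\item[(F3)] If $\psi$ is an inverse branch of $f^n$ defined on $B_R$, then for $|x|\le 3R/4$ the ratio $\psi'(x)/\psi'(0)$ lies in $[c,C]$ and equals $1+O(|x|/R)$ (the Koebe principle). For each $r>0$, the derivative grows uniformly exponentially along orbit segments that avoid $B_r$ (Ma\~n\'e's theorem). See \cite{dMvS}.
\item[(F4)] The support of $\mu$ is a cycle of $q$ intervals. One of them, $I_0$, contains $0$ in its interior. The density of $\mu$ is bounded away from zero on the support. Ces\`aro averages of the images of any absolutely continuous probability converge to $\mu$ in total variation \cite{Ke,dMvS}. For $\mu_0=q\mu|_{I_0}$ we have \cite{KN,Yo}
$$\Bigl|\int g\cdot F\circ f^{qn}\,d\mu_0-\int g\,d\mu_0\int F\,d\mu_0\Bigr|
\le C\lambda^{-n}\|g\|_{\rm Lip}\|F\|_\infty .$$
\end{enumerate}

The first two lemmas are versions of standard estimates that go back to Benedicks and Carleson \cite{BC}. For $\sigma\in(0,1)$ and small $s>0$, let $p=p(s,\sigma)$ be the largest integer such that $|D_k|\le s^{\sigma-1}$ for all $k\le p$. By (\ref{CE}), as $s\to0$ we have $p\to\infty$ and
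\begin{equation}\label{p}
p=O(|\log s|),\qquad |D_p|\ge cs^{\sigma-1},\qquad
|c_k|\ge s^{\sigma/2}\quad(1\le k\le p+1).
\end{equation}

\begin{lem}\label{bind}
Fix $K$ and $\sigma$. If $|z_1-1|\le Ks$ and $|z_{k+1}-f(z_k)|\le Ks$ for $1\le k\le p$, then, as $s\to0$,
$$|z_k-c_k|=O(s^\sigma)\quad(1\le k\le p+1),\qquad \sum_{k=1}^{p+1}|z_k/c_k-1|=o(1).$$
\end{lem}

\begin{proof}
The differences $u_k=z_k-c_k$ satisfy
$$|u_{k+1}|\le 2a|c_k|\bigl(1+|u_k/c_k|\bigr)|u_k|+Ks.$$
Put $K'=2K\sum_{j\ge0}|D_j|^{-1}$. If $|u_i|\le K's^\sigma$ for $i\le k$, then $\sum_{i\le k}|u_i/c_i|=o(1)$ by (\ref{p}). Hence $|u_{k+1}|\le K's|D_k|\le K's^\sigma$, and both claims follow by induction.
\end{proof}

Call a component of $f^{-n}(B_R)$ \emph{regular} if $f^n$ maps it diffeomorphically onto $B_R$. Let $k(R)$ be the least $k\ge1$ with $c_k\in B_R$. By (\ref{CE}), $k(R)/|\log R|\to\infty$ as $R\to0$.

Suppose that $y_0$ lies in an irregular component. Take the least $k\ge1$ such that the component $W$ of $f^{-k}(B_R)$ containing $y_{n-k}$ contains $0$. Then $k\ge k(R)$, and $f^{k-1}$ is monotone on $f(W)$. By (F1),
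\begin{equation}\label{irr}
|y_{n-k}|\le C\lambda^{-k/2}\qquad\mbox{for some $k$ with } k(R)\le k\le n .
\end{equation}
By (F2), the irregular components therefore have total length $O(R^{100})$, uniformly in $n$.

\begin{lem}\label{der}
(i) If $r$ is small, $y_0,\dots,y_{n-1}\notin B_r$ and $y_n\in B_r$, then $|(f^n)'(y_0)|\ge c\lambda^n$, where $c$ and $\lambda$ do not depend on $r$.

(ii) For all $y_0\in I$ and $n\ge1$, we have $|(f^n)'(y_0)|\ge c\lambda^n\min_{i<n}|y_i|$.
\end{lem}

\begin{proof}
(i) For small $r$, (\ref{irr}) shows that the component of $f^{-n}(B_{2r})$ containing $y_0$ is regular. It contains a point $z$ with $f^n(z)=0$, and $|(f^n)'(y_0)|\ge c|(f^n)'(z)|$ by (F3). For each $\eta>0$ there is $c_\eta>0$ such that $R=c_\eta e^{-\eta n}$ satisfies $k(R)>n$. All components of $f^{-n}(B_R)$ are then regular, and (F1), (F3) give $|(f^n)'(z)|\ge cR\lambda^n$. It remains to choose $\eta$ small.

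(ii) For small $y\ne0$ put $p=p(y^2,1/4)$, and call the first $p+1$ steps of the orbit of $y$ a bound segment. Lemma \ref{bind} and (\ref{p}) give
$$|(f^{k+1})'(y)|\ge c|y|\lambda^k\quad(k\le p),\qquad |(f^{p+1})'(y)|\ge c|y|^{-1/2}.$$
Since $p=O(|\log|y||)$, we can decrease $\lambda$ and fix a small $r$ so that the last quantity exceeds $c_1^{-1}\lambda^{p+1}$ for $y\in B_r$. Here $c_1$ is the constant from (i).

Cut the orbit alternately into free segments, each ending at the first entry to $B_r$, and bound segments. A free segment and the complete bound segment after it, of total length $j$, contribute at least $\lambda^j$. The remainder, say of length $j$, is of one of two kinds. It may be a segment avoiding $B_r$, which contributes at least $c\lambda^j$ by (F3). Otherwise it is a free segment followed by an incomplete bound one starting at some $y_i$, and it contributes at least $c|y_i|\lambda^j$.
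\end{proof}

\begin{lem}\label{dens}
(i) There is $\rho>0$ such that, as $r\to0$, uniformly over $n$ and measurable $A\subset B_r$,
$$\mu(A)=(\rho+o(1))|A|+O(r^{10}),\qquad |f^{-n}(A)|\le C|A|+Cr^{10}.$$

(ii) If $R$ is small, $r,s\le R/2$ and $k\ge1$, then $|B_r\cap f^{-k}(B_s)|\le Crs/R+CR^{100}$.
\end{lem}

\begin{proof}
(i) Let $S_n(R)$ be the sum of $|(f^n)'(z)|^{-1}$ over the points $z\in f^{-n}(0)$ lying in regular components of $f^{-n}(B_R)$. For $R=\sqrt r$, (F3) gives
$$|f^{-n}(A)|=S_n(R)\,|A|\,(1+O(\sqrt r))+O(r^{10}).$$
The numbers $S_n(R)$ increase as $R$ decreases, and they are uniformly bounded by (F2). Let $S(R)$ be the upper limit of their Ces\`aro averages. By (F4), the same formula holds with $\mu(A)$ on the left and $S(R)/|I|$ in place of $S_n(R)$. Put $\rho=\lim_{R\to0}S(R)/|I|$. This number is positive by (F4).

(ii) A regular component of $f^{-k}(B_R)$ does not contain $0$. Let $J$ be the part of it that is mapped onto $B_{R/2}$. By (F3), the distance from $J$ to $0$ is at least $c|J|$. So if $J$ meets $B_r$, then $J\subset B_{Cr}$. These intervals $J$ are disjoint, and $f^{-k}(B_s)$ occupies a proportion at most $Cs/R$ of each. The irregular components contribute $O(R^{100})$.
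\end{proof}

Let $y_0$ have law $\nu$ and be independent of the $\xi_n$. By (F2), for $L,K>0$,
\begin{equation}\label{sums}
\PP\Bigl(\sum_{n<N}y_n^{-2}>L^2\Bigr)\le\frac{CN}{L},\qquad
\EE\sum_{n<N,\ |y_n|\ge K\sqrt d}d\,y_n^{-2}\le\frac{CN\sqrt d}{K}.
\end{equation}
For the first bound, apply Markov's inequality to $\sum\min(1,y_n^{-2}L^{-2})$.

For fixed $K\ge1$, call $n$ \emph{critical} if $|y_n|<K\sqrt d$, and put $w_n=y_n/\sqrt d$. The proof of the next lemma follows the method of Collet \cite{Co}; compare also \cite{FF,Zw}.

\begin{lem}\label{Pois}
Let the $\xi_n$ be as in Theorem \ref{Quad}(b), and fix $K$ and $t$. With probability tending to $1$, every critical time $n\le t/\sqrt d+1$ satisfies
\begin{equation}\label{sep}
|y_j|>d^{1/4}\qquad\mbox{for}\quad j\ge0,\quad 0<|j-n|\le M.
\end{equation}
The point process $\{(n\sqrt d,w_n,\Xi_n)\}$ converges in law to the Poisson process $\mathcal P$ on $[0,\infty)\times\RR\times\RR$ with intensity $\rho\,ds\,dw\,\PP(\Xi_0\in d\Xi)$.
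\end{lem}

\begin{proof}
Apply Lemma \ref{dens} with $R=d^{1/8}$ and with the radii $K\sqrt d$ and $d^{1/4}$, in either order. A given pair $n,j$ violates (\ref{sep}) with probability $O(d^{5/8})$. There are $O(Md^{-1/2})$ pairs, which proves the first claim.

For the second claim we first omit the marks $\Xi_n$ and let $y_0$ have law $\mu_0$. Only multiples of $q$ can then be critical. Take a Lipschitz function $\varphi(s,w)\ge0$ with compact support, and put
$$g_j(y)=1-e^{-\varphi(qj\sqrt d,\,y/\sqrt d)},\qquad
F_j=\prod_{i\ge0}(1-g_{j+i}\circ f^{qi}),\qquad A_j=\int F_j\,d\mu_0 .$$
Then $A_j=A_{j+1}-\int g_j\cdot F_{j+1}\circ f^q\,d\mu_0$. By Lemma \ref{dens}, replacing $F_{j+1}\circ f^q$ by $F_{j+M}\circ f^{qM}$ changes the integral by $o(\sqrt d)$. By (F4), the new integral equals $A_{j+M}\int g_j\,d\mu_0+o(\sqrt d)$. Also $A_{j+M}=A_{j+1}+O(M\sqrt d)$. Lemma \ref{dens}(i) now gives
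$$A_j=A_{j+1}\Bigl(1-q\rho\sqrt d\int\bigl(1-e^{-\varphi(qj\sqrt d,w)}\bigr)\,dw\Bigr)+o(\sqrt d).$$
Hence $A_0\to\exp\bigl(-\rho\iint(1-e^{-\varphi})\,ds\,dw\bigr)$, which is the Poisson Laplace functional.

A fixed shift of time changes $\sum_n\varphi(n\sqrt d,w_n)$ by $o(1)$ in probability. So we may replace an initial law by any fixed Ces\`aro average of its images. By (F4), the limit is therefore the same for $\mu_0$, $\mu$ and $\nu$.

Finally, $\Xi_n$ differs by $O(\lambda^{-M})$ from a function of $\xi_n,\dots,\xi_{n+M}$. Under (\ref{sep}) these blocks are disjoint for distinct critical times, and they are independent of $y_0$. This gives independent marks in the limit.
\end{proof}

We turn to pseudotrajectories. The next lemma shows that a passage near the critical point leaves almost no freedom to a shadowing trajectory.

\begin{lem}\label{rigid}
Fix $K$ and $\alpha$. For $n<j\le n+M$, let $x_j$ be a piece of a pseudotrajectory (\ref{noise}) and let $z_j$ be a piece of an exact trajectory, with $|x_j-z_j|\le d^\alpha$. Suppose that $x_{n+1}$ or $z_{n+1}$ is within $Kd$ of $1$. Then
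$$d\xi_n-(x_{n+1}-z_{n+1})=d\,(\Xi_n+o(1)).$$
In particular, if both sequences are also defined at time $n$, then
\begin{equation}\label{square}
a(x_n^2-z_n^2)=d\,(\Xi_n+o(1)).
\end{equation}
\end{lem}

\begin{proof}
Put $p=p(d,\alpha/2)$, so that $p+1\le M$. By Lemma \ref{bind}, one of the sequences $x_{n+k}$, $z_{n+k}$ is within $O(d^{\alpha/2})$ of $c_k$ for $1\le k\le p+1$. Hence both are. By (\ref{p}),
$$\widetilde D_k=\prod_{i=1}^k\bigl(-a(x_{n+i}+z_{n+i})\bigr)=D_k(1+o(1)),\qquad k\le p.$$
The differences $e_j=x_j-z_j$ satisfy $e_{j+1}=-a(x_j+z_j)e_j+d\xi_j$. Therefore
$$e_{n+1}=\frac{e_{n+p+1}}{\widetilde D_p}-d\sum_{k=1}^p\frac{\xi_{n+k}}{\widetilde D_k}.$$
The first term is $O(d^{1+\alpha/2})$, which proves the first formula. The second follows from $a(x_n^2-z_n^2)=d\xi_n-e_{n+1}$.
\end{proof}

Fix the errors and a final time $N$. Given an exact trajectory $(y_n)$, put $x_N=y_N$ and define backwards
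\begin{equation}\label{back}
x_n=\operatorname{sign}(y_n)\sqrt{(1+d\xi_n-x_{n+1})/a}.
\end{equation}
Suppose that $y_n\neq0$ and the radicand is positive for every $n<N$. Then $x_0,\dots,x_N$ satisfy (\ref{noise}), and we put $\Phi_N(y_0)=x_0$.

The map $\Phi_N$ is injective, because $x_0$ determines $y_N$ and the signs of $y_0,\dots,y_{N-1}$. Differentiating $x_N=y_N$ shows that $|\Phi_N'|=J_N:=\prod_{n<N}|y_n/x_n|$. Thus for each measurable subset $A$ of the domain of $\Phi_N$,
\begin{equation}\label{change}
\nu(\Phi_N(A))=\int_A\varrho(x_0)\,J_N\,dy_0 .
\end{equation}
In all applications $|x_0-y_0|\to0$ uniformly, so that $\varrho(x_0)=\varrho(y_0)+o(1)$.

\begin{lem}\label{quiet}
Let $n_0\le n_1$ and $\theta=d\sum_{n_0\le n<n_1}y_n^{-2}$. Suppose that $x_{n_1}$ is given and one of the following holds:
\begin{enumerate}
\item[(i)] $x_{n_1}=y_{n_1}$;
\item[(ii)] $|x_{n_1}-y_{n_1}|=O(\sqrt d)$, and $n_1$ satisfies (\ref{sep}) and is the only critical time in $[n_0,n_1]$.
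\end{enumerate}
If $\theta\le\theta_0$ and $d$ is small, then (\ref{back}) defines $x_n$ for $n_0\le n<n_1$, and
$$\sum_{n_0\le n<n_1}|x_n/y_n-1|\le C\theta+o(1),\qquad
|x_n-y_n|\le Cd\max_{n_0\le j<n_1}|y_j|^{-1}+C|x_{n_1}-y_{n_1}|.$$
The constants $\theta_0>0$ and $C$ depend only on $a$.
\end{lem}

\begin{proof}
Put $e_n=x_n-y_n$, $E_{n_1}=|e_{n_1}|$ and $E_n=(d+E_{n+1})/(2a|y_n|)$. By Lemma \ref{der},
$$E_n=\sum_{j=n}^{n_1-1}\frac{d}{|(f^{j-n+1})'(y_n)|}+\frac{|e_{n_1}|}{|(f^{n_1-n})'(y_n)|}
\le Cd\sum_{j=n}^{n_1-1}\frac{\lambda^{n-j}}{|y_j|}+C\lambda^{n-n_1}|e_{n_1}|.$$
Divide by $|y_n|$ and sum over $n$. The first terms give at most $C\theta$, since $2|y_ny_j|^{-1}\le y_n^{-2}+y_j^{-2}$. The second terms vanish in case (i). In case (ii) they give $O\bigl(\sqrt d\,(d^{-1/4}+\lambda^{-M}d^{-1/2})\bigr)=o(1)$. Thus $\sum E_n/|y_n|\le C\theta+o(1)$, and we may assume that
$$P_n=\prod_{n\le j<n_1}\bigl(1+4E_j/|y_j|\bigr)<2 .$$

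It remains to show by backward induction that $|e_n|\le P_nE_n$. The radicand in (\ref{back}) equals $y_n^2(1+\tau)$, where
$$|\tau|=\frac{|d\xi_n-e_{n+1}|}{ay_n^2}\le\frac{2P_{n+1}E_n}{|y_n|}\le\frac{4E_n}{|y_n|}<1.$$
So $x_n$ is defined, and $|e_n|\le\frac12|y_n||\tau|(1+|\tau|)\le P_nE_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Quad}]
(a) Choose $L$ with $N=o(L)$, $dL^2\to0$ and $dL=o(\eps)$. By (\ref{sums}), the set $A=\{\sum_{n<N}y_n^{-2}\le L^2\}$ has $\nu$-measure $1-o(1)$. By Lemma \ref{quiet}(i), $\Phi_N$ is defined on $A$, with $J_N=1+o(1)$ and $|x_n-y_n|\le CdL\le\eps$. Formula (\ref{change}) gives $\nu(\Phi_N(A))\to1$.

\medskip
(b) Put $N=\lceil t/\sqrt d\,\rceil$. We bound from below the probabilities of the events $T(\eps)\ge N$ and $T(\eps)<N$, and the two bounds will add up to $1$. Define
$$h(w,\Xi)=\frac{|w|}{\sqrt{w^2+\Xi/a}}\quad\mbox{if } aw^2+\Xi>0,\qquad h(w,\Xi)=0\quad\mbox{otherwise}.$$
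The function $h-1$ is integrable in $w$, uniformly for bounded $\Xi$. The substitution $u=\sqrt{w^2+\Xi/a}$ gives
\begin{equation}\label{int}
\int_\RR(h-1)\,dw=-2\sqrt{\max(\Xi,0)/a}.
\end{equation}

\emph{Step 1: the Jacobians.} Fix $\theta\le\theta_0$ and a large $K$. By (\ref{sums}) and Lemma \ref{Pois}, outside an event of probability at most $Ct/(K\theta)+o(1)$ the following conditions hold:
\begin{enumerate}
\item[--] all critical times $n\le N$ satisfy (\ref{sep}) and are less than $N-M$;
\item[--] the sum of $d\,y_n^{-2}$ over noncritical $n<N$ is at most $\theta$.
\end{enumerate}
Moreover, the number of critical times and the values of $|aw_n^2+\Xi_n|^{-1}$ at these times are bounded in probability. In this step, $o(1)$ is understood in probability.

Let $n$ be either $N$ or a critical time, and suppose that $aw_j^2+\Xi_j>0$ for all critical $j<n$. Start the construction (\ref{back}) at time $n$. Between critical times we use Lemma \ref{quiet}. At a critical time $j$, Lemma \ref{rigid} with $z=y$ shows that the radicand equals
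$$d\,(w_j^2+\Xi_j/a+o(1)).$$
Hence $x_j$ is defined and $|y_j/x_j|=h(w_j,\Xi_j)(1+o(1))$. Also $|x_j-y_j|\le|x_j^2-y_j^2|^{1/2}\le C\sqrt d$, with $C$ independent of $K$, so Lemma \ref{quiet}(ii) applies to the preceding segment. By induction, $\Phi_n$ is defined and
\begin{equation}\label{jac}
\max_{j\le n}|x_j-y_j|\le C_0\sqrt d,\qquad
J_n\ge e^{-C\theta}(1-o(1))\prod_{j<n,\ j\ \rm critical}h(w_j,\Xi_j),
\end{equation}
where $C_0$ depends only on $a$.

\emph{Step 2: shadowed pseudotrajectories.} Let $H_K(s)$ be the product of $h(w,\Xi)$ over the points of $\mathcal P$ with time less than $s$ and $|w|<K$. Since $h-1$ is integrable, $H_K(s)$ converges almost surely, as $K\to\infty$, to the product $H(s)$ over all $w$. The exponential formula for Poisson processes and (\ref{int}) give $\EE H(s)=e^{-\kappa s}$.

Almost surely, $\mathcal P$ has no points on the curve $aw^2+\Xi=0$. So the product in (\ref{jac}) with $n=N$ converges in law to $H_K(t)$. Average (\ref{change}) over the errors and truncate at a level $R$. We obtain
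$$\liminf_{d\to0}\PP(T(\eps)\ge N)\ge e^{-C\theta}\Bigl(\EE\min(H_K(t),R)-\frac{CRt}{K\theta}\Bigr).$$
Let $K\to\infty$, then $\theta\to0$ and $R\to\infty$. This gives
\begin{equation}\label{low1}
\liminf_{d\to0}\PP(T(\eps)\ge N)\ge e^{-\kappa t}.
\end{equation}

\emph{Step 3: pseudotrajectories that are not shadowed.} Fix $\eta>0$. For fixed errors and $n<N-M$, let $A_n$ be the set of points $y_0$ such that
\begin{enumerate}
\item[--] $aw_n^2\le\Xi_n-\eta$ (so $n$ is critical, since $K$ is large) and (\ref{sep}) holds;
\item[--] $\Phi_n(y_0)$ is defined and $\max_{j\le n}|x_j-y_j|\le C_0\sqrt d$.
\end{enumerate}
A pseudotrajectory starting in $\Phi_n(A_n)$ has $ax_n^2\le d(\Xi_n-\eta)$. If a trajectory $(z_j)$ stayed within $d^\alpha$ of it up to time $n+M$, then (\ref{square}) would give $z_n^2<0$. Hence on $\Phi_n(A_n)$ we have
\begin{equation}\label{glitch}
n\le T(\eps)<n+M .
\end{equation}

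The sets $\Phi_n(A_n)$ are pairwise disjoint. For indices $n$ and $n'\ge n+M$ this follows from (\ref{glitch}). If $n<n'<n+M$, then $|x_n|=O(\sqrt d)$ on $\Phi_n(A_n)$, whereas $|x_n|\ge d^{1/4}-C_0\sqrt d$ on $\Phi_{n'}(A_{n'})$.

We can therefore sum (\ref{change}) over $n$. Arguing as in Step 2, with the sum $\sum_nJ_n\mathbf 1_{A_n}$ in place of $J_N$, we get
$$\liminf_{d\to0}\PP(T(\eps)<N)\ge
\EE\sum_{(s,w,\Xi)\in\mathcal P,\ s<t}\mathbf 1_{\{aw^2\le\Xi-\eta\}}H(s).$$
By the Mecke formula, the right-hand side equals
$$2\rho\,\EE\sqrt{\max(\Xi_0-\eta,0)/a}\ \int_0^te^{-\kappa s}\,ds .$$
As $\eta\to0$, this tends to $1-e^{-\kappa t}$. Together with (\ref{low1}), this proves the limit law. The variable $\Xi_0$ is symmetric and nonconstant, so $\kappa>0$.

\medskip
(c) Take $N$ as in (b), $\theta\le\theta_0$ small, and $\eta>0$ with $\PP(|\Xi_0|\ge\eta)>0$. By (\ref{sums}) and Lemma \ref{quiet}(i), with probability at least $1-Ct/\sqrt\theta$ the map $\Phi_N$ is defined, $J_N\ge1-C\theta-o(1)$, and $|x_n|\le2|y_n|$ for all $n\le N$. By Lemma \ref{Pois}, with probability at least $1-e^{-cKt}-o(1)$ there is a critical time $n<N-M$ with $|\Xi_n|\ge\eta$.

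Suppose that both events occur and that a trajectory $(z_j)$ is within $\eps$ of $(x_j)$ up to time $N$. Then
$$|x_n^2-z_n^2|\le\eps(4K\sqrt d+\eps)=o(d),$$
contrary to (\ref{square}). By (\ref{change}),
$$\liminf_{d\to0}\PP(T(\eps)<N)\ge(1-C\theta)\bigl(1-Ct/\sqrt\theta-e^{-cKt}\bigr).$$
The left-hand side is nondecreasing in $t$. Letting $K\to\infty$, $t\to0$ and $\theta\to0$, in this order, shows that it equals $1$ for every $t>0$.
\end{proof}

\section{Proof of Theorem \ref{SRB}}

Choose $L\to\infty$ with $N^{1/\beta}=o(L)$, $dL^2\to0$ and $dL=o(\eps)$. Write $y_n=f^n(y_0)$ and $\ell_n=\ell(y_n)\ge1$. Since $\beta<2$,
\begin{equation}\label{tail}
\mu\Bigl(\sum_{n=0}^N\ell_n^2>L^2\Bigr)\le(N+1)\int\min(1,\ell^2/L^2)\,d\mu\le CNL^{-\beta}\to0 .
\end{equation}

Let $u=\dim E^u$. By Fubini's theorem there is a linear map $\pi:\RR^m\to\RR^u$ that is invertible on $E^u(z)$ for almost every $z$. Put
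$$Z_K=\{z:\ \ell(z)\le K,\ \|(\pi|_{E^u(z)})^{-1}\|\le K\}.$$
Then $\mu(Z_K)\to1$ as $K\to\infty$.

The measure $\mu$ is an average of absolutely continuous probabilities $\nu_\Gamma$ on $C^2$ discs $\Gamma$ lying in unstable manifolds. After subdividing, we may assume that $\nu_\Gamma$ has compact support in $\Gamma$, and that near this support $\Gamma$ is the zero set of a $C^2$ submersion $g$ with values in $\RR^{m-u}$.

Fix $\Gamma$ and $K$; constants may now depend on them. Let $A$ be the set of points $y_0$ in the support of $\nu_\Gamma$ such that
$$T_{y_0}\Gamma=E^u(y_0),\qquad y_0,y_N\in Z_K,\qquad \sum_{n=0}^N\ell_n^2\le L^2 .$$
For a sequence $x=(x_0,\dots,x_N)$, put
$$\mathcal F(x)=\bigl(g(x_0);\ x_1-f_0(x_0),\dots,x_N-f_{N-1}(x_{N-1});\ \pi x_N\bigr),$$
and let $\mathcal F_0$ be the same map with every $f_n$ replaced by $f$. Both act between spaces of dimension $m(N+1)$. For $y_0\in A$ and $y=(y_0,\dots,y_N)$, we solve the equation
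\begin{equation}\label{bvp}
\mathcal F(x)=\mathcal F_0(y).
\end{equation}
It says that $x$ is a pseudotrajectory starting on $\Gamma$, with $\pi x_N=\pi y_N$.

\begin{lem}\label{solve}
For small $d$ and $y_0\in A$, equation (\ref{bvp}) has a unique solution with $\max|x_n-y_n|\le c/L$. Uniformly on $A$, this solution satisfies
$$\max|x_n-y_n|\le CdL,\qquad \frac{\det D\mathcal F(x)}{\det D\mathcal F_0(y)}=1+O(dL^2).$$
\end{lem}

\begin{proof}
Let $\mathcal L=D\mathcal F_0(y)$. The equation $\mathcal Lv=w$ reads
$$Dg(y_0)v_0=w_0,\qquad v_j-Df(y_{j-1})v_{j-1}=w_j\quad(1\le j\le N),\qquad \pi v_N=w_{N+1}.$$
The middle equations are satisfied by
$$v_i=\sum_{1\le j\le i}Df^{i-j}(y_j)\Pi^s(y_j)w_j-\sum_{i<j\le N}Df^{i-j}(y_j)\Pi^u(y_j)w_j,$$
and here $v_0\in E^u(y_0)=\ker Dg(y_0)$. To satisfy the first equation, add $Df^i(y_0)v^s$ with a suitable $v^s\in E^s(y_0)$. To satisfy the last one, then add $Df^{i-N}(y_N)v^u$ with a suitable $v^u\in E^u(y_N)$; this does not affect the first equation. Since $y_0,y_N\in Z_K$, we have $|v^s|\le C|w_0|$ and $|v^u|\le C(|w_{N+1}|+|v_N|)$. Thus $\mathcal L$ is invertible, and the blocks of its inverse satisfy
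\begin{equation}\label{green}
\|(\mathcal L^{-1})_{ij}\|\le C\ell_je^{-\chi|i-j|},
\end{equation}
where $\ell_{N+1}=\ell_N$. In particular, $\|\mathcal L^{-1}\|\le CL$ in the maximum norm.

With $x=y+v$, equation (\ref{bvp}) becomes $v=\mathcal L^{-1}R(v)$, where
$$\|R(v)\|\le d+C\|v\|^2,\qquad \|DR(v)\|\le d+C\|v\|.$$
Since $dL^2\to0$, the map $\mathcal L^{-1}R$ is a contraction of the ball $\|v\|\le c/L$, provided $c$ is small. Its fixed point satisfies $\|v\|\le CdL$. Hence $\|R(v)\|\le2d$, and (\ref{green}) gives
\begin{equation}\label{local}
|v_i|\le Cd\sum_j\ell_je^{-\chi|i-j|}.
\end{equation}

Write $D\mathcal F(x)-\mathcal L=\sum_{j=0}^N\Delta_j$, where $\Delta_j$ consists of a single block in row $j$. Its norm is at most $C(d+|v_{j-1}|)$, with the convention $v_{-1}=v_0$. By (\ref{green}), the operator $\mathcal L^{-1}\Delta_j$ has Euclidean norm at most $C\ell_j\|\Delta_j\|$, and its rank is at most $m$. By (\ref{local}), the trace norm of $B=\sum_j\mathcal L^{-1}\Delta_j$ is at most
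$$Cd\sum_{j,k}\ell_j\ell_ke^{-\chi|j-k|}\le CdL^2 .$$
The trace norm bounds the sum of the moduli of the eigenvalues. Therefore $\det(\mathrm{Id}+B)=1+O(dL^2)$.
\end{proof}

Define $\Phi:A\to\Gamma$ by $\Phi(y_0)=x_0$.

\begin{lem}\label{measure}
$\nu_\Gamma(\Phi(A))\ge\nu_\Gamma(A)-o(1)$.
\end{lem}

\begin{proof}
Suppose that $\Phi(y_0)=\Phi(y_0')$. Then $\mathcal F_0(y)=\mathcal F_0(y')$ and $\max|y_n-y_n'|\le2CdL\le c/L$. Uniqueness in Lemma \ref{solve}, applied with $f_n=f$, gives $y=y'$. So $\Phi$ is injective.

Let $F=f_{N-1}\circ\dots\circ f_0$. Then $\pi F(\Phi(y_0))=\pi f^N(y_0)$. By uniqueness and the implicit function theorem, $\Phi$ is locally the restriction of a $C^1$ map of $\Gamma$, with Jacobian
$$\frac{|\det(\pi Df^N|_{T_{y_0}\Gamma})|}{|\det(\pi DF|_{T_{x_0}\Gamma})|}.$$
Eliminating the variables $v_1,\dots,v_N$ shows that $|\det D\mathcal F(x)|$ equals the denominator multiplied by the Jacobian of $g$ at $x_0$ in the direction normal to $\Gamma$. The same holds for $\mathcal F_0$ and the numerator. The normal Jacobian is continuous and positive, and $|x_0-y_0|\to0$. By Lemma \ref{solve}, the Jacobian of $\Phi$ tends to $1$ uniformly on $A$.

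If $\nu_\Gamma$ has a continuous density, the lemma now follows by a change of variables. The general case follows by approximating the density in $L^1$, since the Jacobian is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SRB}]
By Lemma \ref{solve}, every pseudotrajectory starting in $\Phi(A)$ has $T(\eps)\ge N$ when $d$ is small. Average Lemma \ref{measure} over $\Gamma$, using dominated convergence and (\ref{tail}). We obtain
$$\liminf_{d\to0}\PP(T(\eps)\ge N)\ge1-2\,(1-\mu(Z_K)).$$
Now let $K\to\infty$. The argument allows any choice of the maps $f_n$ for each $d$, which gives the uniformity.
\end{proof}

\begin{proof}[Proof of the Corollary]
For these parameters the attractor carries a hyperbolic SRB measure $\mu$ \cite{BY1}. The Markov extension constructed in \cite{BY2} (see also \cite{Yo}) has a base $\Lambda$ with the following properties. On $\Lambda$, stable vectors are contracted at a uniform exponential rate by forward iterates, unstable vectors are contracted in the same way by backward iterates, and the angle between them is bounded away from zero. The points that do not visit $\Lambda$ during the next $n$ steps form a set of measure at most $Ce^{-cn}$.

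Thus $\ell$ is bounded on $\Lambda$ for small $\chi$. Since $Df$ and $Df^{-1}$ are bounded on the attractor, we have $\ell(z)\le C_1\ell(f(z))$. Hence $\mu(\ell>CC_1^n)\le Ce^{-cn}$, so $\mu$ has some tail exponent $\beta>0$. Apply Theorem \ref{SRB} with $N=\lceil d^{-\gamma}\rceil$, where $\gamma<\beta/2$.
\end{proof}

\section{Conclusion}

For almost every quadratic map, typical pseudotrajectories are either Lipschitz shadowed for all time or obey the Hammel--Yorke--Grebogi law, with an explicit limit distribution of the shadowing time. For H\'enon attractors we have proved a polynomial shadowing time, but not the conjectured exponent $1/2$. By Theorem \ref{SRB}, the lower bound with this exponent would follow from the estimate $\mu(\ell>t)\le C/t$, which concerns only the unperturbed map.

\end{document}
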